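\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cc{\mathbf{c}}
\def\mm{\mathfrak{m}}

\begin{document}
\title{Quasipolynomial Bounds on Roth's Theorem\\ in the Squares and Other Polynomial Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset of $\{1,\dots,N\}$ in which $n_1^2+\dots+n_7^2=7n_8^2$ has no solution in distinct integers has density $O(\exp(-c(\log N)^{1/40}))$, and this is best possible apart from the exponent. We prove the same upper bound for every equation $\sum c_iP(n_i)=0$ with $\sum c_i=0$ and enough variables.
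\end{abstract}
\maketitle
\setlength{\parskip}{5pt}

\section{Introduction}
\subsection{Background and previous results}
Let $c_1,\dots,c_s$ be nonzero integers with sum zero, and let $P\in\Z[x]$ have degree $k$. Call a set $A\subseteq[1,N]$ of integers \emph{solution-free} if
\begin{equation}\label{eqn}
c_1P(n_1)+\dots+c_sP(n_s)=0
\end{equation}
has no solution in distinct elements of $A$. When $P(x)=x$, the problem of bounding the density of such a set goes back to Roth \cite{Roth}. Bounds of the form $\exp(-(\log N)^c)$ were obtained by Schoen and Sisask \cite{SS} for four variables and by Kelley and Meka \cite{KM} for three-term progressions. Behrend's construction \cite{Beh} shows that this is the correct shape.

Far less is known for $k\geq2$. The basic result concerns the squares.

\begin{thmA}[Browning and Prendiville, \cite{BP}]
Let $P(x)=x^2$ and $s\geq5$. For every $\epsilon>0$, a solution-free set $A\subseteq[1,N]$ satisfies
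$$\frac{|A|}{N}\ll(\log\log\log N)^{-(s-2)/2+\epsilon}.$$
\end{thmA}

Chow \cite{Chow} treated $k$th powers of primes, saving a power of $\log\log\log\log N$ in the relative density. Qualitative theorems for higher powers and for general polynomials are due to Chow, Lindqvist and Prendiville \cite{CLP} and to Chapman and Chow \cite{CC}.

These proofs transfer the problem to a dense set after passing to a progression whose modulus is divisible by every prime up to some $w$. This forces $w\ll\log N$, and it leaves Fourier coefficients of size about $w^{-1/2}$. With the Kelley--Meka bound as input, such a scheme cannot be expected to give more than $\exp(-(\log\log N)^c)$.

Some equations can be approached differently. If the system $\sum c_in_i^j=0$ $(1\leq j\leq k)$ has a solution in distinct integers, then every long progression contains a solution of (\ref{eqn}). Keil \cite{Keil} and Henriot \cite{Hen} studied this system for $k=2$, and the quasipolynomial bound in Szemer\'edi's theorem announced in \cite{OAI} applies to it. However, the direct analogue of Roth's equation is
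\begin{equation}\label{convex}
P(n_1)+\dots+P(n_{s-1})=(s-1)P(n_s),
\end{equation}
and here strict convexity shows that the system has only constant solutions. To our knowledge, no bound as strong as a power of $\log N$ has been proved for (\ref{convex}) when $k\geq2$, for any $s$.

\subsection{Main results}
Put $s_0=\min\{2^k,k(k+1)\}$. Hua's lemma \cite{Hua} and Vinogradov's mean value theorem \cite{BDG,Woo} give
\begin{equation}\label{mean}
\int_0^1\Big|\sum_{n\leq N}e^{2\pi iP(n)\xi}\Big|^{s_0}d\xi\ll_\epsilon N^{s_0-k+\epsilon}.
\end{equation}
Throughout the paper, constants may depend on $P$ and $c_1,\dots,c_s$.

\begin{theorem}\label{main}
Let $k\geq2$ and $s\geq s_0+4$, so that $s\geq 8$ for quadratic polynomials. Every solution-free set $A\subseteq[1,N]$ satisfies
$$\frac{|A|}{N}\ll\exp\big(-c(\log N)^{1/40}\big).$$
\end{theorem}

In particular, (\ref{eqn}) is soluble in distinct elements of any set of positive integers whose reciprocals have divergent sum. It is also soluble in any set of primes up to $N$ of relative density at least $\exp(-c'(\log N)^{1/40})$, once $N$ is large. Theorem \ref{main} is deduced from a counting result of Bogolyubov type.

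\begin{theorem}\label{bog}
Let $k\geq2$ and $s\geq s_0+4$. Suppose $A\subseteq[1,N]$ has $|A|\geq\delta N$, put $L=\log(2/\delta)$, and assume $N\geq\exp(CL^{40})$. Then there are a positive integer $D\leq\exp(CL^{40})$ and a set $\Theta$ of at most $CL^9$ real numbers with the following property. If $t\in\Z$ satisfies
$$|t|\leq N^k\exp(-CL^{40})\quad\text{and}\quad\|\theta t\|\leq\exp(-CL^3)\ \text{ for all }\theta\in\Theta,$$
then $\sum c_iP(n_i)=Dt$ has at least $N^{s-k}\exp(-CL^{40})$ solutions in $A^s$.
\end{theorem}

This also gives an explicit bound for a family of the partition regular equations of \cite{CLP}.

\begin{corollary}\label{rado}
Let $s\geq8$ and let $b$ be a nonzero integer. If $\log\log N\geq C_br\log\log 3r$, then every $r$-colouring of $[1,N]$ contains a monochromatic solution of $c_1n_1^2+\dots+c_sn_s^2=by^2$.
\end{corollary}

The proof takes its starting point from the work of Hamel, Lyall and Rice \cite{HLR} on S\'ark\"ozy's theorem. They combine a density increment in which the polynomial changes, due to Lucier \cite{Luc}, with the observation of Pintz, Steiger and Szemer\'edi \cite{PSS} that rationals with many different denominators have many different sums. We use the same combination to select the few primes that must be removed at each step. The increment itself comes from the sifting argument of \cite{KM}, in the Bohr set form of Bloom and Sisask \cite{BS}, and from almost-periodicity \cite{CS,San,SS}.

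\subsection{Remark on sharpness}
The shape of the bound in Theorem \ref{main} cannot be improved.

\begin{proposition}\label{lower}
If $c_1,\dots,c_{s-1}>0$ and $s>k$, then there is a solution-free set $A\subseteq[1,N]$ with $|A|\gg N\exp(-C\sqrt{\log N})$.
\end{proposition}

We have not optimized the exponent $1/40$. Our argument needs three more variables than the $s_0+1$ with which (\ref{mean}) yields an asymptotic formula. In particular, it does not improve Theorem A when $5\leq s\leq7$.

\section{Preliminary Notation: The Fourier Transform and Bohr Sets}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. Convolutions, inner products and norms on $\Z$ use counting measure. For a finitely supported real function $g$ we set
$$\widehat g(\xi)=\sum_yg(y)e(-y\xi),\qquad g\circ g(y)=\sum_xg(x)g(x+y).$$
The uniform probability measure on a finite set $X$ is $\mu_X$. The letter $\ell$ always denotes a prime.

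\begin{definition}
Let $H$ be a positive integer, let $\Gamma$ be a finite set of integers containing $1$, and let $\rho>0$. The \emph{Bohr set} of rank $d=|\Gamma|$ and radius $\rho$ is
$$B=B(H,\Gamma,\rho)=\{y\in\Z\cap(-H/2,H/2]:\ |e(\gamma y/H)-1|\leq\rho\text{ for all }\gamma\in\Gamma\}.$$
We put $B_\lambda=B(H,\Gamma,\lambda\rho)$. The set $B$ is \emph{regular} if $\big||B_{1+\lambda}|/|B|-1\big|\leq12d|\lambda|$ whenever $|\lambda|\leq1/12d$.
\end{definition}

We use the standard facts that $|B|\geq(\rho/2\pi)^dH$ and that $B_\lambda$ is regular for some $\lambda\in[1/2,1]$; see \cite{Bou,SS}. Since $1\in\Gamma$, every $y\in B$ has $|y|\leq\rho H/4$. Our radii are at most $1/50s$, so the sums that occur may be computed either in $\Z$ or in $\Z/H\Z$.

\section{Overview of the argument}
We place a weight $P'(n)$ at each value $P(n)$. This defines a majorant $\nu$, and restricting to $n\in A$ defines a function $f\leq\nu$. We try to increase the density of $f$ \emph{relative to $\nu$} on translates of Bohr sets.

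The difficulty is that $\nu$ is biased modulo every prime. A Bohr set may detect this bias, and then the usual increment may only reflect the structure of the squares themselves. We cannot afford to remove all the primes that might matter. Instead we alternate between two phases.

\begin{quotation}
\noindent\textbf{Phase 1} (Changing the modulus): A prime $\ell$ is harmful only if a short integer combination of the frequencies of the Bohr set lies near a fraction $a/\ell$. Adding such combinations for $J$ different primes produces $2^J$ different combinations. A Bohr set of small rank does not have that many, so only a few primes are harmful. We remove them by passing to a progression, which replaces $P$ by an auxiliary polynomial.
\medskip

\noindent\textbf{Phase 2} (The relative increment): On the resulting Bohr set, a convolution $F$ of $m=s_0/2+1$ pieces of $f$ is essentially a dense function. Convolve $F$ with one further piece. Either the result is nearly flat in $L^2$, which gives many solutions, or the autocorrelation of $F$ is large on a smaller Bohr set. The corresponding $2m$-fold convolution of $\nu$ is flat. In the second case, therefore, the relative density of $f$ must increase.
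\end{quotation}

\section{Reduction of Theorems \ref{main} and \ref{bog} to Two Lemmas}
Put $m=s_0/2+1$, so that $m\geq k+1\geq3$ and $s\geq2m+2$, and put $\cc=|c_1\cdots c_s|$. Fix a small constant $\tau>0$ and a large constant $z\geq\cc$; both are determined in Appendix \ref{A}. By decreasing $\delta$ we may assume that $L$ is large, and $o(1)$ refers to $L\to\infty$. We assume $N\geq\exp(CL^{40})$ with $C$ large, and set
$$Q=\exp(L^{15}),\qquad\kappa=\exp(-L^2).$$

We may suppose that $P$ has positive leading coefficient. After replacing $N$ by a number between $\delta N/2$ and $N$, we may also suppose that $A\subseteq(N/2,N]$ and $|A|\geq\delta N/4$.

The proportion of residues $n$ for which $\ell^j\mid P'(n)$ is $O(\ell^{-j/(k-1)})$. Indeed, such an $n$ is $\ell$-adically within $O(\ell^{-j/(k-1)})$ of a root of $P'$. Let $\ell^*$ be the least power of $\ell$ exceeding $(C_0\ell^2/\delta)^k$, where $C_0$ is a large constant. We delete from $A$ every $n$ such that $\ell^*\mid P'(n)$ for some $\ell\leq Q^2$. This leaves $|A|\geq\delta N/8$.

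Call a positive integer $W$ \emph{admissible} if it is divisible by all primes up to $z$, and if every prime factor $\ell$ of $W$ satisfies $\ell\leq Q^2$ and $(\ell^*)^2\mid W$. Call $n$ \emph{nonsingular} for $W$ if $\ell^*\nmid P'(n)$ for all $\ell\mid W$. Define
$$f=\sum_{n\in A}P'(n)1_{\{P(n)\}},\qquad\nu_W=\sum_{\substack{N/4\leq n\leq2N\\ n\text{ nonsingular for }W}}P'(n)1_{\{P(n)\}}.$$
If $W\mid W^*$ are both admissible, then $f\leq\nu_{W^*}\leq\nu_W$. For a finitely supported probability measure $\beta$, let $\alpha(W,\beta)$ be the least number such that
$$f*\beta\leq\alpha(W,\beta)\,\nu_W*\beta\quad\text{everywhere.}$$
Summing this inequality over $\Z$, and recalling that $f\leq\nu_W$, we obtain
\begin{equation}\label{range}
\delta\ll\alpha(W,\beta)\leq1.
\end{equation}

\begin{definition}\label{stage}
The set $B(H,\Gamma,\rho)$ is \emph{nonresonant} for $W$ if
$$\Big\|\sum_{\gamma\in\Gamma}\frac{u_\gamma\gamma}{H}-\frac aq\Big\|>\frac{2Q}{H}$$
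for all integers $|u_\gamma|\leq2Q^2$ and all reduced fractions $a/q$ with $1<q\leq Q^2$ and $(q,W)=1$.

A \emph{stage} consists of an admissible $W\leq N^\tau$ and a regular Bohr set $B_1=B(H,\Gamma,\rho)$ that is nonresonant for $W$ and satisfies
$$d=|\Gamma|\leq L^{10},\qquad\exp(-L^4)\leq\rho\leq1/100s,\qquad N^{k-\tau}\leq H\leq\tau N^k/\cc W.$$
At a stage we fix a regular set $B_2=(B_1)_\lambda$ with $\lambda\in[\kappa/2,\kappa]$. We put $B^{(i)}=B_1$ for $i\in\{1,m+1\}$ and $B^{(i)}=B_2$ for the other $i\leq s$. We also put
$$D_i=\cc W/c_i,\qquad\beta=\frac1s\sum_{i=1}^s\mu_{D_iB^{(i)}},\qquad\alpha=\alpha(W,\beta),$$
where $D_iX=\{D_iy:y\in X\}$. We call $\alpha$ the \emph{density} of the stage.
\end{definition}

Note that $|B_2|\geq H\exp(-O(L^{14}))=HQ^{-o(1)}$ at every stage.

\subsection{Two Key Lemmas}
The first lemma carries out Phase 1, and the second carries out Phase 2.

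\begin{lemma}\label{outer}
Fix a stage and a Bohr set $B'=B(H,\Gamma',\rho')$ of rank $d'\leq L^{10}$ with $\rho'\leq\rho$. There are an admissible multiple $W^*$ of $W$ and a regular Bohr set $B_1^*=B(H^*,\Gamma^*,\rho^*)$, nonresonant for $W^*$, such that
$$|\Gamma^*|\leq d'+1,\qquad\rho'\ll\rho^*\leq\rho',\qquad W^*H^*\leq WH,\qquad\max\{W^*/W,\,H/H^*\}\leq\exp(O(d'L^{30})),$$
and such that
\begin{equation}\label{support}
(\cc W^*/c_j)B_1^*\subseteq D_iB'_{1/2m}\quad\text{for all }i,j.
\end{equation}
\end{lemma}

\begin{lemma}\label{inner}
At every stage, at least one of the following holds.

\emph{(i)} For each $t\in B_2$, the equation $\sum c_iP(n_i)=\cc Wt$ has at least $H^{s-1}N^{-(k-1)s}Q^{-1}$ solutions in $A^s$.

\emph{(ii)} There is a Bohr set $B'=B(H,\Gamma',\rho')$ of rank at most $d+O(L^8)$, with $\rho\exp(-O(L^2))\leq\rho'\leq\rho$, that has the following property. If $W^*$ is an admissible multiple of $W$, and $\beta^*$ is a probability measure supported on $\bigcap_iD_iB'_{1/2m}$, then
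$$\alpha(W^*,\beta^*)\geq(1+c)\alpha.$$
\end{lemma}

\subsection{Proof that Lemmas \ref{outer} and \ref{inner} imply Theorems \ref{main} and \ref{bog}}
Begin with $W=\prod_{\ell\leq z}(\ell^*)^2=\exp(O(L))$, with $H=\lfloor\tau N^k/\cc W\rfloor$ and $\Gamma=\{1\}$, and with a regular radius in $[1/200s,1/100s]$. Nonresonance is immediate because $H$ is much larger than $Q^4$.

Whenever alternative (ii) holds, apply Lemma \ref{outer} to $B'$. By (\ref{support}), the density of the new stage is larger by a factor $1+c$. By (\ref{range}), this can happen only $O(L)$ times. During these steps
$$d\ll L^9,\qquad\rho\geq\exp(-O(L^3)),\qquad W\leq\exp(O(L^{40})),\qquad H\geq N^k\exp(-O(L^{40})),$$
so the requirements of Definition \ref{stage} continue to hold. We therefore reach a stage at which (i) holds. This proves Theorem \ref{bog}, with $D=\cc W$ and $\Theta=\Gamma/H$.

For Theorem \ref{main}, take $t=0$. If $A$ has density at least $\exp(-c(\log N)^{1/40})$, with $c$ small and $N$ large, we obtain at least $N^{s-k-1/2}$ solutions of (\ref{eqn}). Since $s-2\geq s_0$, H\"older's inequality and (\ref{mean}) show that only $O_\epsilon(N^{s-k-1+\epsilon})$ solutions have two equal variables. \qed

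\section{Changing the Modulus: Proof of Lemma \ref{outer}}
Removing rational relations by passing to a progression is a familiar step in equidistribution theory, as in \cite{GT2}. What matters here is that it is needed only a few times. We prove this by adding together frequencies attached to different denominators, as in the inner iteration of \cite{PSS,HLR}. The size of a box takes the place of Plancherel's identity.

\begin{lemma}\label{blow}
Let $\theta\in\R^{d'}$ with $d'\leq L^{10}$, and let $W$ be admissible. There are distinct primes $\ell_1,\dots,\ell_J\leq Q^2$ not dividing $W$, with $J\ll d'\log Q$, such that $U=\prod_j(\ell_j^*)^2$ satisfies
$$\|Uu\cdot\theta-a/\ell\|>1/N$$
whenever $u\in\Z^{d'}$, $|u|_\infty\leq2Q^4$, $\ell\leq Q^2$ and $\ell\nmid aUW$.
\end{lemma}

\begin{proof}
Put $U_0=1$. If $U_{j-1}$ fails the conclusion, let $u_j,a_j,\ell_j$ witness this, and put $U_j=U_{j-1}(\ell_j^*)^2$. Suppose the process runs for $J=\lfloor5d'\log_2Q\rfloor+1$ steps. Since $\log\ell_j^*\ll\log Q$, we have $U_J\leq\exp(O(L^{40}))\leq N^{1/2}$.

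We claim that the $2^J$ subset sums of $u_1,\dots,u_J$ are distinct. Otherwise $u_j=\sum_{i<j}\varepsilon_iu_i$ for some $j$ and some $\varepsilon_i\in\{-1,0,1\}$. For $i<j$, the integer $U_{j-1}/U_{i-1}$ is divisible by $\ell_i$, so $\|U_{j-1}u_i\cdot\theta\|\leq U_J/N$. It follows that
$$Q^{-2}\leq\|a_j/\ell_j\|\leq JU_J/N,$$
which is false.

All the subset sums lie in a box containing at most $(4JQ^4+1)^{d'}\leq Q^{5d'}$ lattice points. Hence $2^J\leq Q^{5d'}$, contradicting the choice of $J$.
\end{proof}

\subsection{Proof of Lemma \ref{outer}}
Apply Lemma \ref{blow} with $\theta=(\gamma/H)_{\gamma\in\Gamma'}$, so that $\log U\ll d'L^{30}$. Put
$$W^*=\cc UW,\qquad H^*=\lfloor H/\cc U\rfloor.$$
For $\gamma\in\Gamma'$, let $\gamma^*$ be an integer nearest to $H^*U\gamma/H$. Let $\Gamma^*$ consist of these integers and $1$. Choose $\rho^*$ between $\rho'/16m\cc^2$ and $\rho'/8m\cc^2$ so that $B_1^*$ is regular. Then $W^*$ is admissible, and the stated bounds hold.

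Each element of $\Gamma^*/H^*$ lies within $1/H^*$ of $0$ or of a coordinate of $U\theta$. A failure of nonresonance would therefore give
$$\|Uu\cdot\theta-a/q\|\leq Q^3/H^*,$$
where $|u|_\infty\leq2Q^2$ and $a/q$ is reduced, with $1<q\leq Q^2$ and $(q,W^*)=1$. Choose a prime $\ell\mid q$ and multiply by $q/\ell$. Since $Q^5/H^*\leq1/N$, this contradicts Lemma \ref{blow}.

Finally, let $y^*\in B_1^*$. Then $(\cc W^*/c_j)y^*=D_iy$, where $y=Uby^*$ and $b=\cc c_i/c_j$ is an integer with $|b|\leq\cc^2$. We have $|y|<H/2$, and for $\gamma\in\Gamma'$,
$$\|\gamma y/H\|\leq\cc^2\big(\|\gamma^*y^*/H^*\|+|y^*|/H^*\big)\leq\cc^2\rho^*/2.$$
Thus $|e(\gamma y/H)-1|\leq\rho'/2m$, which proves (\ref{support}). \qed

\section{The Relative Increment: Proof of Lemma \ref{inner}}
Fix a stage, and choose $x$ with $f*\beta(x)=\alpha\,\nu_W*\beta(x)>0$. For $B\in\{B_1,B_2\}$ write $B^+=B_{1+2\kappa}$. Regularity gives $|B_{1+O(\kappa)}|=(1+o(1))|B|$.

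The next lemma contains everything we need to know about the majorant. It is the only place where nonresonance is used, and it is proved in Appendix \ref{A}.

\begin{lemma}\label{local}
There is an integer $\mm\geq1$ for which the functions $\nu_i(y)=\nu_W(x+D_iy)/\mm$ have the following properties.

\emph{(a)} For $B\in\{B_1,B_2\}$, the sums of $\nu_i$ over $B$ and over $B^+$ are both $(1+o(1))|B|$.

\emph{(b)} Let $\nu_i^+$ be the restriction of $\nu_i$ to $(B^{(i)})^+$. Then
$$\|\nu_1^+*\dots*\nu_m^+\|_2^2\leq1.01\,|B_1||B_2|^{2m-2},$$
and the same holds for $\nu_{m+1}^+*\dots*\nu_{2m}^+$.

\emph{(c)} If $V\geq0$ is finitely supported, $\widehat V\geq0$ and $V(0)\leq\exp(L^3)$, then
$$\big\langle V,(\nu_i1_{B_2})\circ(\nu_i1_{B_2})\big\rangle\leq L^{O(1)}|B_2|^2\Big(1+\big(\E_{y,y'\in B_2^+}V(y-y')^{2k+1}\big)^{1/(2k+1)}\Big).$$
\end{lemma}

We also need the following special case of the almost-periodicity theorem of Schoen and Sisask.

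\begin{lemma}[Theorem 5.4 of \cite{SS}]\label{ap}
Let $X,Y,Z$ be nonempty subsets of $\Z/H\Z$, and let $B$ be a regular Bohr set of rank $d$ and radius $\rho$. Suppose that $E\geq2$, that $|X+B|\leq e^E|X|$, and that $e^{-E}\leq|Y|/|Z|\leq1$. Then there is a Bohr set $B'$, whose frequencies include those of $B$, of rank at most $d+O(E^4)$ and of radius between $\rho d^{-2}e^{-O(E)}$ and $\rho$, such that
$$|\mu_X*\mu_Y*1_Z(t)-\mu_X*\mu_Y*1_Z(0)|\leq0.01\quad\text{for all }t\in B'.$$
\end{lemma}

\subsection{The densities of the pieces}
Put $g_i(y)=f(x+D_iy)/\mm$ and $\alpha_i=\E_{y\in B^{(i)}}g_i(y)$. By Lemma \ref{local}(a) and the choice of $x$,
\begin{equation}\label{avg}
\frac1s\sum_i\alpha_i=(1+o(1))\alpha.
\end{equation}

Let $B'\subseteq(B_2)_\kappa$ be any Bohr set. Let $W^*$ and $\beta^*$ be as in alternative (ii), and write $\alpha^*=\alpha(W^*,\beta^*)$. The measure $\sigma_i(y)=\beta^*(D_iy)$ is a probability measure on $B'_{1/2m}$. Since $f*\beta^*\leq\alpha^*\nu_W*\beta^*$, we have $g_i*\sigma_i\leq\alpha^*\nu_i*\sigma_i$. Because $B^{(i)}+B'+B'\subseteq(B^{(i)})^+$, it follows that
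\begin{equation}\label{dom}
(g_i1_{B^{(i)}})*\sigma_i\leq\alpha^*\,\nu_i^+*\sigma_i.
\end{equation}
Summing (\ref{dom}) gives $\alpha_i\leq(1+o(1))\alpha^*$.

Let $\epsilon=1/100s^2$. If some $\alpha_i$ is at least $(1+\epsilon)\alpha$, then (ii) holds with $B'=(B_2)_\kappa$. By (\ref{avg}), we may therefore assume that
\begin{equation}\label{alli}
\alpha_i\geq(1-s\epsilon)\alpha\quad\text{for all }i.
\end{equation}

Define probability measures
$$f_i=\frac{g_i1_{B^{(i)}}}{\alpha_i|B^{(i)}|},\qquad F=f_1*\dots*f_m,\qquad F'=f_{m+1}*\dots*f_{2m}.$$
By Lemma \ref{local}(b) and (\ref{range}), both $\|F\|_2^2$ and $\|F'\|_2^2$ are at most $e^{O(L)}/|B_1|$. Let $\Phi$ and $\Phi'$ be obtained from $F$ and $F'$ by deleting all values greater than $K/|B_1|$. For a suitable $K=e^{O(L)}$, each of them has total mass at least $0.99$. Finally, put $\Omega=(B_1)_{1+2s\kappa}$.

\subsection{The flat case}
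Suppose first that
\begin{equation}\label{flat}
\|\Phi*f_{2m+1}\|_2^2\leq1.5/|B_1|\quad\text{and}\quad\|\Phi'*f_{2m+2}\|_2^2\leq1.5/|B_1|.
\end{equation}
Fix $t\in B_2$, and put
$$\psi=\Phi*f_{2m+1},\qquad\psi'(y)=\Phi'*f_{2m+2}*\dots*f_s(t-y).$$
Both functions are supported on $\Omega$, have mass at least $0.99$, and have squared $L^2$ norm at most $1.5/|B_1|$. By Cauchy--Schwarz,
$$2\langle\psi,\psi'\rangle=\|\psi+\psi'\|_2^2-\|\psi\|_2^2-\|\psi'\|_2^2\geq\frac{1.98^2}{|\Omega|}-\frac3{|B_1|}\geq\frac1{2|B_1|}.$$
Hence $f_1*\dots*f_s(t)\geq1/4H$.

Each $f_i$ is bounded by $N^{k-1}Q^{o(1)}/H$. So there are at least $H^{s-1}N^{-(k-1)s}Q^{-1}$ tuples with $\sum y_i=t$ and $f_i(y_i)>0$ for all $i$. Each tuple determines $n_i\in A$ with $P(n_i)=x+D_iy_i$. Since $\sum c_i=0$ and $c_iD_i=\cc W$, we get $\sum c_iP(n_i)=\cc Wt$. Thus (i) holds.

\subsection{Sifting}
Now suppose that (\ref{flat}) fails. By symmetry, we may assume that its first inequality fails. The function $v=|B_1|\,\Phi\circ\Phi$ then satisfies
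$$0\leq v\leq K,\qquad\widehat v\geq0,\qquad\langle v,f_{2m+1}\circ f_{2m+1}\rangle>1.5.$$
Let $p_0$ be the least integer exceeding $C_1L$, where $C_1$ is a large constant, and put $p=(2k+1)p_0$. By Jensen's inequality, $\langle v^{p_0},f_{2m+1}\circ f_{2m+1}\rangle\geq1.5^{p_0}$. Lemma \ref{local}(c) applies with $V=v^{p_0}$, and gives
$$1.5^{p_0}\leq e^{O(L)}\Big(1+\big(\E_{y,y'\in B_2^+}v(y-y')^p\big)^{1/(2k+1)}\Big).$$
The implied constant does not depend on $C_1$. For large $C_1$, the last expectation is therefore at least $1.45^p$.

Choose regular dilates $B_3$ of $B_2$ and $B_4$ of $B_3$, each by a factor in $[\kappa/2,\kappa]$. We have $\mu_{B_2^+}\leq2\mu_{(B_2)_{1+3\kappa}}*\mu_{B_3}$. Hence there is $t_0\in(B_2)_{1+3\kappa}$ with
\begin{equation}\label{big}
\E_{y\in B_2^+}\E_{y'\in t_0+B_3}\,v(y-y')^p\geq1.4^p.
\end{equation}

Put $\phi=|B_1|\Phi/K$, which takes values in $[0,1]$. Choose $x_1,\dots,x_p\in\Omega$ and $\xi_1,\xi_1',\dots,\xi_p,\xi_p'\in[0,1]$ uniformly and independently. Define
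$$A_1=\{y\in B_2^+:\phi(x_j+y)>\xi_j\text{ for all }j\},\qquad A_2=\{y'\in t_0+B_3:\phi(x_j+y')>\xi_j'\text{ for all }j\}.$$
For $y\in B_2^+$ and $y'\in t_0+B_3$, the probability that $y\in A_1$ and $y'\in A_2$ is
$$(\lambda v(y-y'))^p,\qquad\text{where }\lambda=\frac{|B_1|}{K^2|\Omega|}\geq\frac1{2K^2}.$$

Let $R$ be the proportion of pairs $(y,y')\in B_2^+\times(t_0+B_3)$ that lie in $A_1\times A_2$. Let $R'$ be the proportion that lie in $A_1\times A_2$ and have $v(y-y')\leq1.3$. By (\ref{big}),
$$\E(R-100R')\geq(1.4\lambda)^p-100(1.3\lambda)^p\geq\lambda^p.$$
We can therefore fix an outcome with $R\geq\exp(-O(L^2))$ and $R'\leq R/100$. Put
$$Z=\{h\in A_1-A_2:v(h)>1.3\}.$$
Then $y-y'\in Z$ for at least $99\%$ of the pairs in $A_1\times A_2$. Also $0.99|A_1|\leq|Z|\leq2|B_2|$. If $|A_1|>|Z|$, we retain only the $|Z|$ elements of $A_1$ that occur in the most such pairs; this does not decrease the proportion.

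\subsection{The increment}
We have $|A_2+B_4|\leq2|B_3|\leq\exp(O(L^2))|A_2|$. Apply Lemma \ref{ap} with $X=A_2$, $Y=-A_1$, $B=B_4$ and $E=O(L^2)$. We obtain a Bohr set $B'\subseteq B_4$ whose rank and radius are as required in (ii), and for which
\begin{equation}\label{period}
\E_{y\in A_1}\E_{y'\in A_2}\,v(y-y'+t)\geq1.3\times0.98>1.27\quad\text{for all }t\in B'.
\end{equation}

Let $W^*$, $\beta^*$, $\alpha^*$ and $\sigma_i$ be as before, and put $\sigma=\sigma_1*\dots*\sigma_m$. The measure $\sigma\circ\sigma$ is supported on $B'$. Averaging (\ref{period}) against it gives
$$1.27\leq\|v*(\sigma\circ\sigma)\|_\infty=|B_1|\,\|\Phi*\sigma\|_2^2\leq|B_1|\,\|F*\sigma\|_2^2.$$
On the other hand, applying (\ref{dom}) to each factor gives
$$F*\sigma\leq\Big(\prod_{i=1}^m\frac{\alpha^*}{\alpha_i|B^{(i)}|}\Big)\,\nu_1^+*\dots*\nu_m^+*\sigma.$$
By Lemma \ref{local}(b) and (\ref{alli}), we conclude that
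$$1.27\leq1.01\prod_{i=1}^m(\alpha^*/\alpha_i)^2\leq\frac{1.01}{0.99}(\alpha^*/\alpha)^{2m}.$$
Hence $\alpha^*\geq1.2^{1/2m}\alpha$, and (ii) holds. \qed

\appendix
\section{Exponential Sum Estimates: Proof of Lemma \ref{local}}\label{A}
Fix $i$ and write $\nu=\nu_i$. After reflecting $y$ if necessary, we may assume that $D=D_i$ is positive. It is a multiple of $W$ with the same prime factors.

\subsection{Auxiliary polynomials}
For nonsingular $r$, let $\Delta_r$ be the largest divisor of $P'(r)$ composed of primes dividing $W$. Put
$$q_r=D/\Delta_r,\qquad h_r(n)=\frac{P(r+q_rn)-P(r)}{D}.$$
For every $\ell\mid W$ we have $\operatorname{ord}_\ell D>2\operatorname{ord}_\ell\Delta_r$. It follows that $\Delta_n=\Delta_r$ throughout the class $r+q_r\Z$. Taylor's formula shows that $h_r\in\Z[x]$, and that $h_r$ is a nonzero linear polynomial modulo each $\ell\mid W$. By Hensel's lemma, $h_r$ permutes the residues modulo every power of such a prime.

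The nonsingular $n$ with $P(n)\equiv x\pmod D$ form a disjoint union of classes $r+q_r\Z$. Let $\mm=\sum_r\Delta_r$ be the number of such $n$ modulo $D$. The permutation property, applied with $W$ in place of $D$, shows that $\mm$ equals the corresponding count modulo $W$. So $\mm$ does not depend on $i$, and it is positive because $f*\beta(x)>0$.

For a reduced fraction $a/q$ define
$$G(a/q)=\frac1\mm\sum_r\Delta_r\,\E_{n\bmod q}\,e\Big(-\frac aq\Big(h_r(n)+\frac{P(r)-x}D\Big)\Big).$$
Then $G(0)=1$, and $G(a/q)=0$ if $(q,W)>1$. If $(q,W)=1$, each inner average has the modulus of a normalized complete sum for $P$.

For $\ell>z$, such a complete sum modulo $\ell^j$ is $O(\ell^{-1/2})$ when $j=1$, by Weil's bound. It is $O(\ell^{-1})$ when $j\geq2$, since only roots of $P'$ modulo $\ell$ contribute. It is also $O(\ell^{-j/k})$, by Hua's bound \cite{Hua}. Therefore $|G(a/q)|^2\leq w(q)$, where $w$ is multiplicative and
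$$w(\ell^j)=\begin{cases}0,&\ell\mid W,\\ C\ell^{-1-(j-1)/k},&\ell\nmid W.\end{cases}$$
For large $z$ we have $w\leq1$. Since $m-1/2\geq\max\{k+1/2,\,5/2\}$, Euler products give
\begin{equation}\label{wsum}
w(q)^{1/2}\ll q^{-1/3k},\qquad\sum_{q>1}q\,w(q)^{m-1/2}\ll z^{-1/2}.
\end{equation}

\subsection{Weyl sums}
Fix a smooth function $\varphi_0:\R\to[0,1]$ that is supported in $(-1/2,1/2)$ and equals $1$ on $[-1/4,1/4]$. Put $\varphi(y)=\varphi_0(y/H)$. Let $\mathcal R\subseteq\R/\Z$ be the set of fractions whose denominator is at most $Q$ and coprime to $W$. We claim that
\begin{equation}\label{weyl}
\widehat{\nu\varphi}(\xi)=\sum_{\zeta\in\mathcal R}G(\zeta)\widehat\varphi(\xi-\zeta)+O(HQ^{-1/3k}),\qquad\int_0^1|\widehat{\nu\varphi}|^{2m-1}\ll H^{2m-2}.
\end{equation}

Because $DH\leq\tau N^k$, the interval $x+D[-H,H]$ lies inside $[P(N/4),P(2N)]$ when $\tau$ is small. Thus
$$\widehat{\nu\varphi}(\xi)=\frac1\mm\sum_r\sum_{\substack{n\equiv r\,(q_r)\\ N/4\leq n\leq 2N}}P'(n)\,\varphi\Big(\frac{P(n)-x}D\Big)e\Big(-\xi\,\frac{P(n)-x}D\Big),$$
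and the weight multiplying the exponential has total variation $O(N^{k-1})$. Let $\mathfrak M$ be the set of $\xi=a/q+\lambda$ with $q\leq N^{1/9}$ and $|\lambda|\leq N^{1/9}/H$.

For $\xi\in\mathfrak M$, split each class into $q$ subclasses and compare the sums with integrals. The error for each class is $O(qN^{k-1}(1+H|\lambda|))$, so
\begin{equation}\label{major}
\widehat{\nu\varphi}(\xi)=G(a/q)\widehat\varphi(\lambda)+O(HN^{-1/2}).
\end{equation}

For $\xi\notin\mathfrak M$, let $a_k$ be the leading coefficient of $P$. Dirichlet's theorem gives a reduced fraction $b/q'$ with $q'\leq N^{k-1/10}$ and $|a_k\xi/D-b/q'|\leq N^{1/10-k}/q'$. We must have $q'>N^{1/10}$, since otherwise $\xi\in\mathfrak M$. Detect the class $r+q_r\Z$ with additive characters, which changes only the linear coefficient of the phase. Weyl's inequality \cite[Lemma 2.4]{Vau} and partial summation then give
\begin{equation}\label{minor}
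\widehat{\nu\varphi}(\xi)\ll N^{k-2\eta}\leq HN^{-\eta},
\end{equation}
where $\eta>0$ depends only on $k$ and we take $\tau\leq\eta/s_0$.

The first part of (\ref{weyl}) follows from (\ref{wsum}), (\ref{major}), (\ref{minor}) and the rapid decay of $\widehat\varphi$. For the second part, $\mathfrak M$ contributes $O(H^{2m-2})$ by (\ref{major}) and (\ref{wsum}). Counting solutions with (\ref{mean}) gives
$$\int_0^1|\widehat{\nu\varphi}|^{s_0}\ll N^{k(s_0-1)+\tau}\leq H^{s_0-1}N^{s_0\tau}.$$
Since $2m-1=s_0+1$, this and (\ref{minor}) handle the complement of $\mathfrak M$.

\subsection{Cutoffs}
Let $B\in\{B_1,B_2\}$ and $\lambda\in\{-\kappa,0,2\kappa\}$. Multiplying $\varphi$ by a trapezoidal function of $\gamma y/H$ for each $\gamma\in\Gamma$ produces a \emph{cutoff} $\chi$ with
$$1_{B_{1+\lambda}}\leq\chi\leq1_{B_{1+\lambda+\kappa}}.$$
The trapezoids have slopes at most $\exp(O(L^4))$, so their $u$th Fourier coefficients are at most $\exp(O(L^4))/(1+u^2)$. Writing $\theta=(\gamma/H)_{\gamma\in\Gamma}$, we obtain
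\begin{equation}\label{cut}
\chi(y)=\varphi(y)\sum_{u\in\Z^d}b_ue(yu\cdot\theta),\qquad\sum_u|b_u|\leq Q^{o(1)},\qquad\sum_{|u|_\infty>Q^2}|b_u|\leq Q^{-3/2}.
\end{equation}

Let $\Xi\subseteq\R/\Z$ be the set of points within $Q/H$ of some $u\cdot\theta$ with $|u|_\infty\leq Q^2$. Outside $\Xi$ we have $\widehat\chi\ll HQ^{-3/2}$. By nonresonance, the translates $\zeta+\Xi$ with $\zeta\in\mathcal R$ are pairwise disjoint.

Apply (\ref{weyl}) to each term of (\ref{cut}) with $|u|_\infty\leq Q^2$, and bound the other terms trivially. Those $\zeta$ with $\xi\notin\zeta+\Xi$ make a negligible contribution, by the decay of $\widehat\varphi$. We find that
\begin{equation}\label{model}
\widehat{\nu\chi}(\xi)=M(\xi)+O(HQ^{-1/4k}),\qquad M(\xi)=\sum_{\zeta\in\mathcal R}G(\zeta)\,(1_\Xi\widehat\chi)(\xi-\zeta),
\end{equation}
where at most one summand is nonzero for each $\xi$. Moreover, by (\ref{wsum}), (\ref{weyl}) and (\ref{cut}), both $\widehat{\nu\chi}$ and $M$ have $(2m-1)$th moment at most $Q^{o(1)}H^{2m-2}$.

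\subsection{Proof of (a) and (b)}
Taking $\xi=0$ in (\ref{model}) gives $\sum\nu\chi=\sum\chi+O(HQ^{-1/4k})$. The cutoffs with $\lambda=-\kappa$ and $\lambda=2\kappa$ now give (a), because $|B|\geq HQ^{-o(1)}$.

For (b), take cutoffs $\chi_i$ for $B^{(i)}$ with $\lambda=2\kappa$. By Plancherel's identity, the required norm is at most $\int\prod_{i\leq m}|\widehat{\nu_i\chi_i}|^2$. Replace the $2m$ factors by their main terms one at a time. By H\"older's inequality and the moment bounds, the total error is at most $H^{2m-1}Q^{-1/4k+o(1)}$, which is negligible.

The translates of $\Xi$ are disjoint, so the main term is at most
$$\Big(\sum_qq\,w(q)^m\Big)\|\chi_1*\dots*\chi_m\|_2^2\leq\big(1+O(z^{-1/2})\big)\|\chi_1\|_2^2\prod_{i=2}^m\|\chi_i\|_1^2.$$
This proves (b) once $z$ is large enough. The other group of indices is treated identically. \qed

\subsection{Proof of (c)}
Take the cutoff $\chi$ for $B_2$ with $\lambda=0$. Let $\pi$ be the probability measure proportional to $\chi\circ\chi$, so that $\pi\leq2\mu_{B_2^+}\circ\mu_{B_2^+}$. By (\ref{model}),
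$$|\widehat{\nu\chi}(\xi)|^2\leq\sum_{q\leq Q}w(q)\sum_{a=1}^q|\widehat\chi(\xi-a/q)|^2+O(H^2Q^{-1/4k}).$$
Integrate this against $\widehat V\geq0$, which has integral $V(0)\leq Q^{o(1)}$. We obtain
\begin{equation}\label{Tbound}
\langle V,(\nu\chi)\circ(\nu\chi)\rangle\ll|B_2|^2\big(1+\E_\pi[TV]\big),\qquad T(y)=\sum_{q\leq Q,\ q\mid y}q\,w(q).
\end{equation}
By H\"older's inequality, it suffices to show that $\E_\pi T^{1+\varrho}\leq L^{O(1)}$, where $\varrho=1/2k$.

Let $q\leq Q^2$ be coprime to $W$. By nonresonance, no nonzero fraction $a/q$ lies in $\Xi$. Hence
$$\pi(q\Z)=\frac1q\sum_{a=1}^q\frac{|\widehat\chi(a/q)|^2}{\widehat\chi(0)^2}\leq\frac2q.$$
Expand one factor of $T$, and apply H\"older's inequality on each set $q\Z$. This gives
$$\E_\pi T^{1+\varrho}\leq\sum_{q\leq Q}q\,w(q)\,\pi(q\Z)^{1-\varrho}\big(\E_\pi[1_{q\Z}T]\big)^\varrho\leq2\sum_{q\leq Q}w(q)\Big(\sum_{q'\leq Q}w(q')(q,q')\Big)^\varrho.$$

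Let $\bar q$ be the product of the $\omega(q)$ distinct primes dividing $q$. Then $(q,q')\leq(q/\bar q)(\bar q,q')$. An Euler product therefore bounds the inner sum by $C^{\omega(q)}(q/\bar q)(\log Q)^{O(1)}$. Since $\varrho<1/k$, a second Euler product bounds the whole expression by
$$(\log Q)^{O(1)}\prod_{\ell\leq Q}\big(1+O(1/\ell)\big)=L^{O(1)}.$$
Together with (\ref{Tbound}), this proves (c). \qed

\section{Proofs of Proposition \ref{lower} and Corollary \ref{rado}}
\subsection{Proof of Proposition \ref{lower}}
Let $X=\max_{n\leq N}|P(n)|$. Behrend's construction \cite{Beh} gives a set $S\subseteq[1,X]$ with $|S|\gg X\exp(-C\sqrt{\log X})$ in which $\sum c_ix_i=0$ has only constant solutions. Averaging over $|t|\leq2X$, we find $t$ such that
$$A=\{n\in[1,N]:P(n)+t\in S\}$$
has $|A|\gg N|S|/X$. In any solution of (\ref{eqn}) from $A$, all the values $P(n_i)$ are equal. Since $s>k$, the $n_i$ cannot be distinct. \qed

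\subsection{Proof of Corollary \ref{rado}}
We use induction on the number of colours, as in \cite{CLP}, and we allow constants to depend on $b$. Let $N_r$ be the least $N$ for which the conclusion holds with $r$ colours, and put $N_0=1$.

Let $L=\log2r$, and suppose that $N\geq\exp(CL^{40})$ with $C$ large. Apply Theorem \ref{bog}, with $P(x)=x^2$, to a largest colour class $A$. Proposition A.2 of \cite{GT1} states that for any real numbers $\theta_1,\dots,\theta_d$ and any $X\geq1$, some positive integer $n\leq X$ has $\|\theta_jn^2\|\ll dX^{-c/d^2}$ for all $j$. We therefore find $n\leq N^{1/2}$ with
$$\|bD\theta n^2\|\ll L^9N^{-c/L^{18}}\quad\text{for all }\theta\in\Theta.$$

Let $M=N^{c'/L^{18}}$, where $c'$ is small. For every positive integer $u\leq M$, the integer $t=bDn^2u^2$ satisfies the conditions of Theorem \ref{bog}. So $y=Dnu\leq N$ satisfies $by^2=\sum c_in_i^2$ for some $n_i\in A$.

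If one of these $y$ lies in $A$, we are done. Otherwise the progression $\{Dnu:1\leq u\leq M\}$ uses at most $r-1$ colours. The equation is homogeneous, so we are done in this case too if $M\geq N_{r-1}$. Thus
$$\log N_r\ll(\log2r)^{18}\log N_{r-1}+(\log2r)^{40},$$
and iterating gives $\log N_r\leq\exp(O(r\log\log3r))$. \qed

\end{document}
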